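# Sharp global well-posedness of the Kawahara equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the periodic Kawahara equation is globally well-posed in $H^{-2}(\mathbb T)$, and that its solution map is discontinuous in $H^s(\mathbb T)$ for every $s<-2$. Previously, local well-posedness was known for $s\ge-3/2$ and global well-posedness for $s\ge-1$. We also prove global well-posedness on the line down to the optimal exponent $s=-2$.

## 1. Introduction

We study real solutions of
$$\partial_tu-\partial_x^5u+\beta\partial_x^3u+\partial_x(u^2)=0,\qquad u(0)=u_0, \tag{1.1}$$
on $\mathbb T=\mathbb R/2\pi\mathbb Z$ or on $\mathbb R$, where $\beta\in\mathbb R$. Data in $H^\infty$ have global smooth solutions, by the energy method and conservation of the $L^2$ norm and the Hamiltonian.

**Known results.** On $\mathbb T$, Hirayama [8] proved local well-posedness for $s\ge-1$. Kato [11] proved local well-posedness for $s\ge-3/2$ and global well-posedness for $s\ge-1$. He also showed that the solution map is not $C^3$ for $s<-3/2$, so Picard iteration cannot go further. To our knowledge these results have not been improved; see the recent account in [1]. On $\mathbb R$, Kato [10] proved local well-posedness for $s\ge-2$ and ill-posedness for $s<-2$. Global well-posedness was proved for $s\ge-7/4$ by Chen and Guo [4], and for $s\ge-38/21$ by Kato [12].

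For periodic KdV the true threshold $s=-1$ lies below the threshold for iteration [9, 13, 17], and the proofs of this use complete integrability. We determine the true threshold for (1.1), where integrability is not available.

**Theorem 1.1.** *Let $-2\le s<0$. For every $T>0$, the solution map of (1.1) on smooth data extends uniquely to a continuous map $H^s(\mathbb T)\to C([-T,T];H^s(\mathbb T))$. The extension is a flow, and*
$$\|u(t)\|_{H^s}\le C(1+|t|)^{11|s|}\|u_0\|_{H^s},\qquad C=C(s,\beta,\|u_0\|_{H^{-2}}). \tag{1.2}$$

As in [9, 13], rough solutions are the unique limits of smooth solutions.

**Theorem 1.2.** *For every $T>0$ there is a sequence of smooth mean-zero data, tending to $0$ in $H^s(\mathbb T)$ for every $s<-2$, whose solutions do not tend to $0$ in $\mathcal D'((0,T)\times\mathbb T)$.*

**Theorem 1.3.** *Theorem 1.1 also holds with $\mathbb R$ in place of $\mathbb T$.*

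**The method.** There are two obstacles at $H^{-2}$.

First, two waves of frequency $K$ force the low frequencies with strength $K^4$. In Section 4 we remove this forcing by a downward induction on scales, using approximate local conservation laws. This is the main new construction. It gives an effective equation at each scale and leads to global bounds (Section 5).

Second, resonances shift the time frequency of the $k$-th mode by as much as $|k|$. In Section 6 we show that this shift changes in time by only $O(1)$. This is enough to compare two solutions (Section 7).

We use ideas from modified energies [4, 5], normal forms [2, 18], data-dependent phases [19], short-time Strichartz estimates [15], and the equicontinuity arguments of [13, 14]. The endpoint needs an $L^5$ Strichartz estimate without loss. For the parabola, lossless $L^q$ estimates for $q<6$ were recently proved by Deng, Fan, Guo, Guo and Luo [6], answering a question of Bourgain [3]. We need a version for uniformly convex sequences, so we include a proof, in the spirit of the high–low method [7, 16].

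**Notation.** Put $D=-i\partial_x$, $p(k)=k^5+\beta k^3$ and $L=\partial_t-ip(D)$, so that (1.1) reads $Lu=-\partial_x(u^2)$. The letters $K,M,N,\kappa$ denote powers of two.

Fix a smooth even $\varphi$ with $1_{[-1,1]}\le\varphi\le1_{[-2,2]}$. Set $\varphi_N=\varphi(\cdot/N)$, $S_N=\varphi_N(D)$ and $P_N=S_N-S_{N/2}$.

Unless stated otherwise, $I$ is a time interval with $|I|\le1$. We write $\|\cdot\|_{q,r}$ for the $L^q_t(I;L^r_x)$ norm, and $\|\cdot\|_q=\|\cdot\|_{q,q}$. Constants may depend on $\beta$. Everything from Lemma 2.2 to the end of Section 5 applies on both $\mathbb T$ and $\mathbb R$.

## 2. A Strichartz estimate without loss

**Proposition 2.1.** *Suppose $\omega:\mathbb Z\to\mathbb R$ satisfies $1\le\omega(n+1)-2\omega(n)+\omega(n-1)\le B$, and let $f=\sum a_ne^{i(nx+\omega(n)t)}$. For $2\le q<6$,*
$$\|f\|_{L^q([0,1]\times\mathbb T)}\le C(q,B)\|a\|_{\ell^2}.$$

*Proof.* Write $\omega=\omega_0/8+\omega_1$ with $\omega_0$ integer-valued and $|\omega_1|\le1/16$. Expanding $e^{it\omega_1}$ in a power series and rescaling time, we may assume that $\omega$ is integer-valued. We then work on $\mathbb T^2$ with normalized measure, and take $a$ finitely supported. By strict convexity,
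$$\text{the vectors }(n-m,\ \omega(n)-\omega(m)),\ n\ne m,\text{ are distinct.} \tag{2.1}$$
This proves the case $q=4$.

Let $f_J$ be the partial sum over $n\in J$, and let $\nu(J)=\sum_{n\in J}|a_n|^2$. A *Whitney pair* of length $H\geq1$ is a pair $(J_1,J_2)$ of nonadjacent dyadic intervals of length $H$ whose parents are adjacent.

*Step 1. For a Whitney pair with $\nu(J_1),\nu(J_2)\le1$,*
$$|\{\min(|f_{J_1}|,|f_{J_2}|)>\alpha\}|\lesssim\alpha^{-6}. \tag{2.2}$$

Regard the functions as periodic on $\mathbb R^2$, and measure as density. Make the linear change of variables that sends the frequency $(n,\tau)$ to $(n/H,(\tau-vn)/H^2)$, where $v$ is a slope of $\omega$ on $J_1$. The two spectra now lie on Lipschitz graphs whose slopes are $O(1)$ and range over intervals separated by $\gtrsim1$.

Let $\ell$ be a large integer. Split $J_1$ and $J_2$ greedily into $O(\ell)$ blocks $E$ of consecutive integers, each a singleton or of mass $\nu(E)\le1/\ell$. Let $g=\sum_E|f_E|^2$. Its mean $\bar g$ is at most $2$, and $\|g-\bar g\|_{L^2}^2\le2/\ell$ by (2.1). If $\mathcal M$ is the Hardy–Littlewood maximal operator, the periodic open set $\mathcal O=\{\mathcal Mg>3\}$ therefore has density $O(1/\ell)$. Outside $\mathcal O$, Cauchy–Schwarz gives $|f_{J_i}|\lesssim\sqrt\ell$.

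Decompose $\mathcal O$ into Whitney squares, and let $W$ be one of them, of side $\varrho$. Choose a Schwartz function $\eta$ adapted to $W$, with $|\eta|\ge1$ on $W$ and spectrum in the ball of radius $1/\varrho$. There is a point outside $\mathcal O$ within distance $O(\varrho)$ of $W$, so
$$\sum_E\|\eta f_E\|_{L^2(\mathbb R^2)}^2\lesssim\varrho^2.$$
Call $E$ *short* if its rescaled length is at most $1/\varrho$, and *long* otherwise. Bernstein's inequality gives $\sum_{\rm short}|f_E|^2\lesssim1$ on $W$. So the short blocks contribute $O(\sqrt\ell)$ to $f_{J_i}$ on $W$.

Let $F_i=\eta\sum f_E$, summed over the long blocks in $J_i$. The spectra of the summands have bounded overlap, so $\|F_i\|_{L^2}^2\lesssim\varrho^2$. Translates of the $1/\varrho$-neighborhoods of the two graphs meet in area $O(\varrho^{-2})$, also if one graph is reflected in the origin. Cauchy–Schwarz on the Fourier side gives
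$$\|F_1F_2\|_{L^2}^2\lesssim\varrho^{-2}\|F_1\|_{L^2}^2\|F_2\|_{L^2}^2\lesssim|W|.$$
Hence, for $C$ large, the part of $W$ where $\min_i|f_{J_i}|>C\sqrt\ell$ has measure $O(\ell^{-2}|W|)$. The squares have bounded size, so summing over them gives density $O(\ell^{-3})$. This proves (2.2).

*Step 2. Improving the exponent.* Suppose the proposition holds for some $q_0\in[4,6)$. A product is the maximum times the minimum, so (2.2) and homogeneity give
$$\|f_{J_1}\overline{f_{J_2}}\|_{L^{r_1}}\lesssim(\nu(J_1)\nu(J_2))^{1/2}\qquad\text{if }1/r_1>1/q_0+1/6.$$
Fix $2<r<r_1$ and normalize $\|a\|_{\ell^2}=1$. Then $|f|^2=O(1)+\sum_Hh_H$, where $h_H=\sum f_{J_1}\overline{f_{J_2}}$ is summed over the Whitney pairs of length $H$.

After division by $(\nu(J_1)\nu(J_2))^{1/2}$, the nonzero summands are orthonormal by (2.1) and bounded in $L^{r_1}$. By Riesz–Thorin there is $\sigma\in(1,2)$ such that
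$$\|h_H\|_{L^r}^2\lesssim\Big(\sum(\nu(J_1)\nu(J_2))^{\sigma/2}\Big)^{2/\sigma}\lesssim\sum\nu(J_1)\nu(J_2)\nu(J_{12})^{-\gamma}.$$
Here $\gamma=2/\sigma-1\in(0,1)$ and $J_{12}$ is the convex hull of $J_1\cup J_2$. The last step uses Hölder's inequality and $\sum\nu(J_{12})\lesssim1$.

The function $h_H$ has spatial frequencies of size $\sim H$. So the Littlewood–Paley inequality gives
$$\Big\|\sum_Hh_H\Big\|_{L^r}^2\lesssim\sum_{n<m}|a_n|^2|a_m|^2\nu([n,m])^{-\gamma}\le\int_0^1y^{-\gamma}\,dy<\infty.$$
Thus the proposition holds whenever $2/q>1/q_0+1/6$. Iterating from $q_0=4$ reaches every $q<6$. ∎

**Lemma 2.2.** *If $f$ has frequencies in $M/2\le|k|\le2M$, with $M\geq1$, and $\|f\|_{\infty,2}\le A$, then*
$$\|f\|_5\lesssim A+A^{5/6}\big(M^{-3}\|Lf\|_{1,2}\big)^{1/6}.$$

*Proof.* Bounded $M$ is covered by Bernstein's inequality, so assume $|p''|\sim M^3$ on the support. Let $q=28/5$. On a time interval of length at most $M^{-3}$, a free solution with unit $L^2$ norm has $L^q_{t,x}$ norm $O(M^{-3/q})$. On $\mathbb T$ this is Proposition 2.1 after rescaling time, applied to each sign of $k$. On $\mathbb R$ it follows by interpolating the usual $L^6$ estimate with $L^2$.

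Split $I$ into $O(M^3+\|Lf\|_{1,2}/A)$ such intervals, on each of which $Lf$ has $L^1L^2$ norm at most $A$. Duhamel's formula gives $\|f\|_q^q\lesssim A^q(1+M^{-3}\|Lf\|_{1,2}/A)$. Finally, $\|f\|_5^5\le(\|f\|_q^q)^{5/6}(\|f\|_2^2)^{1/6}$. ∎

## 3. Multilinear symbols

We write $m(f_1,\dots,f_n)$ for the operator with symbol $m(k_1,\dots,k_n)$, and $m(f)=m(f,\dots,f)$. Throughout, $k=\sum k_i$ and $k_{ij}=k_i+k_j$.

Let $\|m\|_{\mathcal B}$ be the infimum of the total variations of measures with Fourier transform $m$. This is an algebra norm. The operator is a superposition of products of translates, so it obeys Hölder's inequality with constant $\|m\|_{\mathcal B}$.

With $\Omega=\sum p(k_i)-p(k)$, we have
$$L\,m(f_1,\dots,f_n)=(i\Omega m)(f_1,\dots,f_n)+\sum_jm(f_1,\dots,Lf_j,\dots,f_n). \tag{3.1}$$
Put $Q=\frac52(k^2+\sum k_i^2)+3\beta$. Then
$$\Omega=-kk_1k_2Q\quad(n=2),\qquad\Omega=-k_{12}k_{13}k_{23}Q\quad(n=3). \tag{3.2}$$
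The second formula also holds for $n=4$ on the hyperplane $k=0$.

For $K\ge N$, let $\mathcal S^n(K,N)$ denote the real smooth symbols with two properties:

- They are supported where $\max|k_i|\sim K$ and $|k_{12}|,|k_3|,\dots,|k_n|\lesssim N$.
- Their derivatives of each order in the variables $(k_1-k_2)/K,\ k_{12}/N,\ k_3/N,\dots,k_n/N$ are $O(1)$.

Such symbols have $\mathcal B$ norm $O(1)$. We write $\mathcal S^n(K)=\mathcal S^n(K,K)$. The subscripts $e$ and $o$ mean even and odd under a simultaneous change of all signs.

We take $N$ large in terms of $\beta$, so that $Q\sim K^2$ on the support. Since $k_{12}$ divides $p(k_1)+p(k_2)$, multiplication by $\Omega/(NK^4)$ preserves the class.

**Lemma 3.1.** *Let $m\in\mathcal S^4_o(K,N)$, or let $m\in\mathcal S^3_o(K)$ and $N=K$. There are even symbols $\sigma,j$ in the corresponding class such that, for all $f$,*
$$i\,m(f)=\frac1{NK^4}(i\Omega\sigma)(f)+\frac1N\partial_x\,j(f).$$

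*Proof.* If $K\lesssim N$, symmetrize $m$. At a point with $k=k_{12}=0$, changing all signs merely permutes the coordinates. So $m$ vanishes there, and likewise where $k=k_{13}=0$ or $k=k_{23}=0$. On $\{k=0\}$ these three linear forms are pairwise independent. Three applications of Taylor's formula, together with (3.2), show that $m$ is smoothly divisible by $\Omega/(NK^4)$ on $\{k=0\}$.

If $K\gg N$, symmetrize only under the permutation $(12)(34)$. Again $m$ vanishes where $k=k_{12}=0$. Now $|k_{13}k_{23}Q|\sim K^4$ on the support, so the same divisibility holds.

Extend the quotient off $\{k=0\}$, as a function of $k_1,\dots,k_{n-1}$ times a cutoff in $k/N$, and call it $\sigma$. Then $m-\Omega\sigma/(NK^4)$ vanishes on $\{k=0\}$, so it equals $(k/N)j$. Finally, take the even parts of $\sigma$ and $j$. ∎

## 4. The effective equation at scale $N$

### Setup

Define
$$\|f\|_{H_\kappa}^2=\sum_{N\ge\kappa}N^{-4}\|S_Nf\|_{L^2}^2\sim\|(\kappa+|D|)^{-2}f\|_{L^2}^2,\qquad
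\|u\|_{X_\kappa(I)}^2=\sum_{N\ge\kappa}N^{-4}\|S_Nu\|_{\infty,2}^2.$$
Fix $R\ge1$ and let $\kappa\ge\kappa_0(R,\beta)$ be large. In Sections 4 and 5, constants may depend on $R$ but not on $\kappa$. Let $u$ be a nonzero smooth solution, and suppose
$$a:=\|u\|_{X_\kappa(I)}\le R.$$
Set
$$\Lambda=a+\Big(\sum_{N\ge\kappa}N^{-4}\|S_Nu\|_5^2\Big)^{1/2}.$$
Choose a frequency envelope $(c_N)_{N\ge\kappa}$ with $\sum c_N^2\lesssim1$, $c_N\ge(\kappa/N)^{1/10}$ and $2^{-1/10}\le c_{2N}/c_N\le2^{1/10}$, such that
$$\|S_Nu\|_{\infty,2}\le aN^2c_N,\qquad\|S_Nu\|_5\le\Lambda N^2c_N.$$

For $1\le j\le5$ we write
$$F=O_j(A)\quad\text{if}\quad\|F\|_{5/j}\lesssim A\Lambda^j.$$
Indices add under products. When the total would exceed $5$, we put the surplus factors in $L^\infty$, using bounds such as $\|S_Nu\|_\infty\lesssim aN^{5/2}$.

Define
$$\pi_K=\varphi_K(k_1)\varphi_K(k_2)-\varphi_{K/2}(k_1)\varphi_{K/2}(k_2),\qquad
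b_K=\frac{\varphi_{K/16}(k)\,\pi_K}{k_1k_2Q}\in K^{-4}\mathcal S^2_e(K).$$
For $K>16N$, (3.2) gives $S_N(i\Omega b_K)(f)=-\partial_xS_N\pi_K(f)$.

Since $u$ is smooth, we can choose $K_*$ so large that $\sum_{K>K_*}\|\pi_K(u)\|_{5/4}\le\Lambda^4$. No constant below depends on $K_*$. Let $\sum'$ denote the sum over $16N<K\le K_*$, and set
$$r_N=S_N{\sum}'b_K(u),\qquad F_N=-\partial_xS_N(S_{16N}u)^2.$$
Then $r_N=O_2(1)$, $\|r_N\|_{\infty,1}\lesssim a^2$ and $F_N=\partial_xO_2(N^4c_N^2)$. Moreover,
$$LS_Nu=F_N+S_N{\sum}'(i\Omega b_K)(u)+O_4(N). \tag{4.1}$$

**Proposition 4.1.** *For each $N\ge\kappa$ there is a real function $Y_N=S_Nu-r_N-h_N$, with frequencies in $|k|\le2N$, such that*
$$\|h_N\|_{\infty,1}\lesssim a^3N^{-3/2},\qquad h_N=O_2(N^{-3/2}),\qquad h_N=O_3(N^{-2}c_N), \tag{4.2}$$
$$LY_N=F_N+G_N+O_4(N)+O_5(N^{-1}). \tag{4.3}$$
*Here $G_N=\partial_xS_N\sum'K^{-4}g_{K,N}(u)$ with $g_{K,N}\in\mathcal S^3_e(K,N)$. The function $h_N$ and the remainders have frequencies $O(N)$. They are sums of multilinear expressions in $u(t)$ whose symbols depend only on $N$, $K_*$ and $\beta$.*

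We first record some consequences. Put $\rho_N=r_N+h_N$. Then $G_N=\partial_xO_3(N^2)$, and
$$\rho_N=O_2(1),\qquad\|\rho_N\|_{\infty,1}\lesssim a^2. \tag{4.4}$$
By Bernstein's inequality, for $M\ge\kappa$ and $f\in\{u,Y_N,r_N,\rho_N\}$,
$$S_Mf=O_1(M^2c_M),\qquad\|S_Mf\|_{\infty,2}\lesssim aM^2c_M,\qquad\|S_Mf\|_\infty\lesssim aM^{5/2}. \tag{4.5}$$

For $m\in\mathcal S^n(K,N)$ we write
$$m[Y]=m(Y_{CK},Y_{CK},Y_{CN},\dots,Y_{CN}).$$
Here $C\ge2$ is a fixed dyadic constant, large enough that the cutoffs $S_{CK}$ and $S_{CN}$ equal $1$ on the support. In each slot we may thus substitute $Y=u-r-h$.

The proposition is proved by downward induction on $N$, using the next two lemmas.

### A local conservation law

**Lemma 4.2.** *Let $K\geq\kappa$, and assume Proposition 4.1 at all scales $\ge2K$. Let $b=b_K$ or $b=K^{-4}\varphi_K(k_1)\varphi_K(k_2)$. There is a real function $e$ such that $e-b(u)$ satisfies the bounds (4.2) with $N=K$, and*
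$$Le=(i\Omega b)(Y_{2K})+\partial_x\big(K^{-4}j(u)+O_4(c_K^2)\big)+O_5(K^{-1}). \tag{4.6}$$
*Here $j\in\mathcal S^3_e(K)$, except that for the second choice of $b$ it need not vanish near the origin.*

*Proof.* Let $\mathcal Q$ stand for any finite sum
$$i\sum_{K'\ge K}K^{-3}K'^{-4}m_{K'}(u),\qquad m_{K'}\in\mathcal S^4_o(K',K).$$

*The quadratic term.* Omitting the subscript $2K$, we have
$$b(Y,LY)=b(u,F)+\big[b(u,G)-b(r,F)\big]-b(h,F)-b(\rho,G)+b\big(Y,O_4(K)+O_5(K^{-1})\big).$$
The bracket is of type $\mathcal Q$. The terms after it are $O_5(K^{-4}K^3)$. By (3.1),
$$Lb(Y)=(i\Omega b)(Y)+iK^{-3}m(u)+\mathcal Q+O_5(K^{-1}),$$
where
$$m=-2K^3\,b(k_1,k_{23})\,k_{23}\,\varphi_{32K}(k_2)\varphi_{32K}(k_3).$$
For $b=b_K$ we have $m\in\mathcal S^3_o(K)$. For the second choice, the symmetrization of $m$ equals $-4k/(3K)$ near the origin. We cut this part off smoothly and include it in $j$. In both cases Lemma 3.1 gives
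$$iK^{-3}m(u)=K^{-8}(i\Omega\sigma)(u)+K^{-4}\partial_xj(u),\qquad\sigma\in\mathcal S^3_e(K).$$

*The cubic correction.* We claim that
$$K^{-8}L\sigma[Y]=K^{-8}(i\Omega\sigma)(u)+\mathcal Q+O_5(K^{-1}).$$
Apply (3.1). The symbol $K^{-8}\Omega\sigma$ has norm $O(K^{-3})$. Substitute $Y=u-r-h$ in the corresponding term. The terms with one $r$ and two $u$'s are of type $\mathcal Q$. Those with one $h$, or with at least two $\rho$'s, are $O_5(K^{-3}K^2)$.

Next consider $K^{-8}\sigma(Y,Y,LY)$; the other slots are treated identically. The term $K^{-8}\sigma(u,u,F)$ is of type $\mathcal Q$. Both $\sigma(Y,Y,F)-\sigma(u,u,F)$ and $\sigma(Y,Y,G)$ are $O_5(K^7)$. The remainders in (4.3) contribute $O_5(K^{-5/2})$. This proves the claim.

*The quartic corrections.* Collect the terms of type $\mathcal Q$ in $L(b(Y)-K^{-8}\sigma[Y])$. By Lemma 3.1, each summand equals
$$K^{-4}K'^{-8}(i\Omega\sigma_{K'})(u)+\partial_xO_4(c_K^2c_{K'}^2),\qquad\sigma_{K'}\in\mathcal S^4_e(K',K).$$
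Expand $K^{-4}K'^{-8}\big(L\sigma_{K'}[Y]-(i\Omega\sigma_{K'})(u)\big)$ using (3.1). Its terms have the following $O_5$ bounds.

| Source | Bound |
|---|---|
| $\rho$ in slot 3 or 4 | $K^{-3}K'^{-4}\cdot K'^4c_{K'}^2K^2=K^{-1}c_{K'}^2$ |
| $\rho$ in slot 1 or 2 | $K^{-3}K'^{-4}\cdot K'^2K^4\le K'^{-1}$ |
| $F$ in slot 1 or 2 | $K^{-4}K'^{-8}\cdot K'^7K^4=K'^{-1}$ |
| $F$ in slot 3 or 4 | $K^{-4}K'^{-8}\cdot K'^4K^7\le K'^{-1}$ |
| the other terms of (4.3) | $K'^{-5/2}$ |

The sum over $K'\ge K$ is $O_5(K^{-1})$. Thus (4.6) holds with
$$e=b(Y_{2K})-K^{-8}\sigma[Y]-\sum_{K'}K^{-4}K'^{-8}\sigma_{K'}[Y].$$

Finally, $b(Y)-b(u)=-b(\rho,u+Y)$. By (4.4) and (4.5), this term and $K^{-8}\sigma[Y]$ are $O_3(K^{-2}c_K)$. Putting one factor in $L^\infty$ gives the other two bounds in (4.2). The quartic corrections satisfy the same bounds, with an extra factor $K^{-3/2}$. ∎

### Removing cubic forcing

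**Lemma 4.3.** *Let $N\geq\kappa$, $K>16N$ and $J\in\mathcal S^3_e(K)$. Assume Proposition 4.1 at all scales $\ge2K$. Then*
$$K^{-4}\partial_xS_NJ(u)=Le'+K^{-4}\partial_xS_Ng(u)+O_4(Nc_K^2)+O_5(K^{-1}),$$
*where $g\in\mathcal S^3_e(K,N)$. The function $e'$ is real, has frequencies in $|k|\le2N$, and satisfies the bounds (4.2) at scale $K$.*

*Proof.* If $K\lesssim N$, take $g=J$ and $e'=0$. Otherwise we may cut $J$ off smoothly to $|k|\le\epsilon K$, with $\epsilon$ a small constant. Two of the input frequencies then have size $\sim K$. After a partition of unity and a permutation of the inputs, we may assume $|k_{13}|,|k_{23}|\sim K$ on the support. Set
$$g=\varphi_{2N}(k)\varphi_N(k_{12})J,\qquad
\chi=k\varphi_N(k)\frac{1-\varphi_N(k_{12})}{k_{12}},\qquad
\sigma=-\frac{K^{-4}\chi J}{k_{13}k_{23}Q}.$$
By (3.2), $K^{-4}\partial_xS_N(J-g)(u)=(i\Omega\sigma)(u)$.

Decompose $\chi=\sum_{M>N}\chi_M$ according to $|k_{12}|\sim M$. Then $\|\chi_M\|_{\mathcal B}\lesssim N/M$, and $|k_3|\lesssim M$ on the support of $\chi_M$. Using also $k_3/k_{12}=k/k_{12}-1$, we find
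$$\|\sigma\|_{\mathcal B}\lesssim K^{-8},\qquad\|k_3\sigma\|_{\mathcal B}\lesssim NK^{-8},\qquad\|\Omega\sigma\|_{\mathcal B}\lesssim NK^{-4}.$$
Let $e'=\sigma(Y_{CK})$. It satisfies (4.2) by (4.5). In the expansion (3.1) of $Le'$:

- Replacing $Y$ by $u$ in $(i\Omega\sigma)(Y)$ costs $O_4(Nc_K^2)$.
- The term with $F=\partial_xO_2(K^4)$ in slot 3 is $O_4(Nc_K^2)$, by the bound on $k_3\sigma$.
- The terms with $F$ in slot 1 or 2 are $O_4\big(\sum_{M\lesssim K}\frac NMK^{-8}K^7c_K^2M^2\big)=O_4(Nc_K^2)$.
- The other terms of (4.3) contribute $O_5(K^{-1})$. ∎

### Proof of Proposition 4.1

If $16N\ge K_*$, take $Y_N=S_Nu$ and use (4.1). Otherwise, assume the proposition at all larger scales. Let $e_K$ and $j_K$ be given by Lemma 4.2 for $b=b_K$. By (4.1) and (4.6),
$$L\Big(S_Nu-S_N{\sum}'e_K\Big)=F_N-\partial_xS_N{\sum}'\big[\pi_K(u)-\pi_K(Y_{2K})+K^{-4}j_K(u)\big]+O_4(N)+O_5(N^{-1}). \tag{4.7}$$
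Omitting the subscript $2K$,
$$\pi_K(u)-\pi_K(Y)=2\pi_K(u,r)-\pi_K(r,r)+\pi_K(2u-r-\rho,\,h).$$
The last term is $O_4(c_K^2)$, which is summable in $K$.

In the first two terms, insert $r=\sum_{32K<K'\le K_*}b_{K'}(u)$ and sum over $K$ first. The sums telescope:
$$\sum_{16N<K\le M}\pi_K(f,g)=S_Mf\cdot S_Mg-S_{16N}f\cdot S_{16N}g.$$
Since $b_{K'}(u)=O_2(c_{K'}^2)$, this gives
$${\sum}'\pi_K(r,r)=O_4\Big(\sum_{K',K''}c_{K'}^2c_{K''}^2\Big)=O_4(1).$$
Similarly, $\sum'\pi_K(u,r)$ is the sum, over $K'\le K_*$ with $K'/64>16N$, of
$$S_{K'/64}u\cdot S_{K'/64}b_{K'}(u)-S_{16N}u\cdot S_{16N}b_{K'}(u).$$
These two products have symbols in $K'^{-4}\mathcal S^3_e(K')$ and $K'^{-4}\mathcal S^3_e(K',N)$ respectively.

So the right side of (4.7) has the form (4.3), apart from a sum $\sum'K^{-4}\partial_xS_NJ_K(u)$ with $J_K\in\mathcal S^3_e(K)$. Apply Lemma 4.3 to each $J_K$ and set
$$Y_N=S_Nu-S_N{\sum}'e_K-{\sum}'e'_K.$$
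Summing the bounds of the two lemmas gives (4.2) and (4.3).

It remains to check that the constants do not grow during the induction.

1. The cubic symbols are built from the explicit quadratic symbols by a fixed number of operations. The quartic symbols are built from these in the same way. So all symbol bounds are uniform.
2. For large $\kappa_0$, the constants in (4.4) and (4.5) do not depend on those in (4.2), because $h_N$ enters with a factor $N^{-3/2}$.
3. The constants we obtain in (4.2) depend only on (4.4) and (4.5).
4. The $O_4$ constant in (4.3) depends only on those already fixed.
5. The $O_5$ constant depends on those already fixed, and on its own inductive value only with a factor $O(\kappa^{-3/2})$.

Choosing the constants in this order, and then $\kappa_0$, closes the induction. ∎

## 5. Global bounds

**Lemma 5.1.** $\Lambda\lesssim\kappa^{2/11}a$.

*Proof.* Let $Z=\Lambda/a$, so $1\le Z<\infty$. The terms $F_N$ and $G_N$ are derivatives of functions with $L^\infty L^1$ norms $O(a^2N^4)$ and $O(a^3N^{5/2})$ respectively. For $2\le M\le2\kappa$, (4.3) and Bernstein's inequality therefore give
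$$\|LP_MY_\kappa\|_{1,2}\lesssim M^{3/2}\kappa^4a\,(1+\kappa^{-3}Z^5).$$
Using either Bernstein's inequality or Lemma 2.2,
$$\|P_MY_\kappa\|_5\lesssim\kappa^2a\,\min\{M^{3/10},\ \kappa^{1/3}M^{-1/4}\}\,(1+\kappa^{-1/2}Z^{5/6}).$$
The two expressions in the minimum agree at $M=\kappa^{20/33}$. Summing in $M$, and treating $S_1Y_\kappa$ by Bernstein's inequality, we get
$$\|Y_\kappa\|_5\lesssim\kappa^2a(\kappa^{2/11}+Z^{5/6}).$$

For $M>\kappa$ we have $\|F_{2M}\|_{1,2}\lesssim M\|S_{32M}u\|_4^2\lesssim M^5c_M^2\Lambda^2$. Bernstein's inequality for the other terms of (4.3) gives $\|LY_{2M}\|_{1,2}\lesssim M^5c_MaZ^5$. By Lemma 2.2,
$$\|P_MY_{2M}\|_5\lesssim M^2c_MaZ^{5/6}.$$
Since $\|\rho_M\|_5\lesssim M^{4/5}a$, the same bounds hold for $S_\kappa u$ and $P_Mu$. Summing gives $Z\lesssim\kappa^{2/11}+Z^{5/6}$, and the lemma follows. ∎

**Proposition 5.2.** *If $u$ is a smooth solution, $\|u_0\|_{H_1}\le R/3$ and $\kappa\ge C_R(1+T)^{11}$, then*
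$$\|u\|_{X_\kappa([-T,T])}\le2\|u_0\|_{H_\kappa}. \tag{5.1}$$
*Moreover, for $-2\le s<0$ and $|t|\le T$,*
$$\|(\kappa+|D|)^su(t)\|_{L^2}\lesssim_s\|(\kappa+|D|)^su_0\|_{L^2}. \tag{5.2}$$

*Proof.* Integrate (4.6) in $x$, with the second choice of $b$. By (3.2), all terms on the right except the last are $x$-derivatives. So on an interval $I$ with $|I|\le1$ and $a\le R$, the oscillation of $K^{-4}\|S_Ku(t)\|_{L^2}^2$ is
$$\lesssim K^{-3/2}a^3+K^{-1}\Lambda^5\lesssim K^{-1}\kappa^{10/11}a^2.$$
Let $A(\tau)=\|u\|_{X_\kappa([-\tau,\tau])}$ for $\tau\le T$. Sum over unit intervals and over $K\ge\kappa$. As long as $A(\tau)\le R$, this gives
$$A(\tau)^2\le\|u_0\|_{H_\kappa}^2+C(1+T)\kappa^{-1/11}A(\tau)^2.$$
Since $A$ is continuous, (5.1) follows. This also gives (5.2) for $s=-2$. For $-2<s<0$, apply (5.1) at all scales $K\geq\kappa$ and use
$$\sum_{K\ge\kappa}K^{2s+4}\|f\|_{H_K}^2\sim\|(\kappa+|D|)^sf\|_{L^2}^2.\qquad∎$$

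In particular, (1.2) holds for smooth solutions.

**Proof of Theorem 1.3.** Kato's local theorem [10] gives, for $s\ge-2$, a solution map that is Lipschitz from each ball of $H^s(\mathbb R)$ into $C([-\tau,\tau];H^s)$, with $\tau>0$ depending only on the radius. By (1.2), for smooth data we can iterate it up to any time $T$ with a uniform step. The theorem follows by density. ∎

## 6. Reduction to a diagonal equation

From now on we work on $\mathbb T$, and $u$ has mean zero. In this section constants may depend on $\kappa$ as well as $R$. Thus $\Lambda\lesssim1$, and $O_j(A)$ simply denotes a bound $O(A)$ in $L^{5/j}$.

We write $O_*(N)$ for a function of norm $O(N)$ in $L^{5/4}_{t,x}+L^1_tL^2_x$. At frequencies $O(N)$ this includes $O_4(N)$ and $O_5(N^{1/2})$.

For $N>\kappa$, let $\Delta_N$ be the sharp projection to $N/2<|k|\le N$. Let $\Delta_\kappa$ be the sharp projection to $|k|\le\kappa$. Projections to intervals are uniformly bounded on $L^q$ for $1<q<\infty$.

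Call an expression *admissible* if it is a finite sum $i\Delta_N\sum_{K\ge N}m_K(u)$, where the $m_K$ are real symbols on $\mathbb Z^3$, supported as in $\mathcal S^3(K,N)$, with $\|m_K\|_{\mathcal B}\lesssim NK^{-4}$. An admissible expression is $O_3(N^3)$. Note that $\Delta_NG_N$ is admissible, and that $\|1_{k_{12}\ne0}\|_{\mathcal B}\le2$.

**Lemma 6.1.** *For $N>\kappa$ there is a real function $B_N$ with $B_N=O_2(c_N^2)$ and $\|B_N\|_{\infty,2}\lesssim N^{1/2}$, such that $z_N=\Delta_N(Y_N-B_N)$ satisfies*
$$Lz_N=\text{admissible}+O_*(N).$$

*Proof.* Let $Y=Y_{32N}$ and $V=D^{-1}Y$, where $D^{-1}$ discards the mean. Summing (4.5) dyadically, and using (4.3), we obtain
$$V=O_1(Nc_N),\qquad\|V\|_\infty\lesssim N^{3/2},\qquad LV=O_2(N^4)+O_3(N^2)+O_4(N)+O_5(N^{-1}). \tag{6.1}$$
Since $u$ has mean zero, $DV=S_{32N}u+O_2(1)$.

Let $\psi=\varphi_N-\varphi_{N/4}$, and define
$$n=\frac{2N^3\psi(k)\varphi_{16N}(k_1)\varphi_{16N}(k_2)}{kQ}\in\mathcal S^2_o(N),\qquad B'=N^{-3}n(Y,V).$$
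By (3.1), $\Delta_NLB'$ is a sum of three terms.

The first is $-2\Delta_N(\partial_xS_{16N}Y\cdot S_{16N}DV)$. Substitute $Y=u-r-h$. We obtain $\Delta_NF_N$, admissible terms linear in $r$, and $O_4(N)$.

The second is $N^{-3}\Delta_Nn(Y,LV)$. It equals the admissible term $N^{-3}\Delta_Nn(u,D^{-1}F_{32N})$ plus $O_*(N)$.

The third is
$$N^{-3}\Delta_Nn(LY,V)=iN^{-2}\Delta_N\mu(u,u,V)+O_*(N),$$
where $\mu\in\mathcal S^3_e(N)$ is supported in $N/4\le|k|\le2N$. This term needs a further correction.

Any part of $\mu$ of the form $(k_3/N)\mu'$, with $\mu'\in\mathcal S^3(N)$, is acceptable, since
$$N^{-3}\mu'(u,u,DV)=N^{-3}\mu'(u)+O_4(N).$$
We may therefore assume $|k_3|\le N/20$ on the support. Then $|k_{12}|\ge N/5$ and $|k_{13}+k_{23}|=|k+k_3|\ge N/5$. After a partition of unity and an exchange of the first two inputs, we may also assume $|k_{13}|\gtrsim N$.

Let $\mu_0=\mu(k,0,0)\varphi(100k_2/N)\varphi(100k_3/N)$. The difference $\mu-\mu_0$ vanishes where $k_{23}=k_3=0$. Hence
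$$\mu=\mu_0+\frac{k_{23}}N\mu_1+\frac{k_3}N\mu_2,$$
with $\mu_1,\mu_2\in\mathcal S^3_o(N)$. Multiplying by a cutoff, we arrange that all three symbols are supported where $|k_{12}|,|k_{13}|\sim N$.

The $\mu_2$ term is acceptable. Since $\mu_0$ is symmetric in $k_2$ and $k_3$,
$$N^{-2}\mu_0(u,u,V)=N^{-2}\mu_0(u,DV,V)+O_4(N)=\tfrac12N^{-2}(k_{23}\mu_0)(u,V,V)+O_4(N).$$
By (3.2), $\frac12k_{23}\mu_0=N^{-4}\Omega\sigma_0$ and $k_{23}\mu_1=N^{-4}\Omega\sigma_1$, with $\sigma_0\in\mathcal S^3_e(N)$ and $\sigma_1\in\mathcal S^3_o(N)$. With $Y'=Y_{CN}$, put
$$B''=N^{-6}\sigma_0(Y',V,V)+N^{-7}\sigma_1(Y',Y',V).$$
In the expansion (3.1) of $LB''$, replacing $Y'$ by $u$ in the $\Omega$ terms costs $O_4(N)$. By (4.3) and (6.1), the terms containing $LY'$ or $LV$ are $O_4(N)+O_5(N^{-1})$. Thus $LB''$ equals the remaining $\mu_0$ and $\mu_1$ terms, up to $O_*(N)$.

Take $B_N=B'+B''$. It is real, by the parities of the symbols and because $V$ is purely imaginary. Its bounds follow from (4.5) and (6.1). ∎

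**Proposition 6.2.** *Fix $t_0\in I$. For $N>\kappa$ there are functions $w_N=\Delta_Nw_N$ such that*
$$\|w_N-\Delta_Nu\|_{\infty,2}\lesssim N^{1/2},\qquad\|w_N\|_5\lesssim N^2,\qquad Lw_N=i\theta(t,D)w_N+O_*(N). \tag{6.2}$$
*The symbol $\theta$ is real, and uniformly for $t\in I$ and $|k|>\kappa$,*
$$\theta(t,k)=\sum_j\gamma(k,j)|\hat u(t_0,j)|^2+O(1),\qquad|\gamma(k,j)|\lesssim\frac{|k|}{(|k|+|j|)^4}. \tag{6.3}$$
*The coefficients $\gamma$ depend only on $\kappa$, $K_*$ and $\beta$.*

*Proof.* Put $B_\kappa=0$, $z_\kappa=\Delta_\kappa Y_\kappa$ and $z=\sum_{N\ge\kappa}z_N$. Then
$$u-z=\sum_N\Delta_N(h_N+B_N)+\sum_{K\le K_*}\Big(\sum_{\kappa\le N<K/16}\Delta_N\Big)b_K(u)=O_2(1).$$
Also $\|z_N-\Delta_Nu\|_{\infty,2}\lesssim N^{1/2}$. Together with Lemma 6.1, this gives
$$\|S_Kz\|_{\infty,2}+\|S_Kz\|_5\lesssim K^2c_K,\qquad\|S_KLz\|_1\lesssim K^3.$$
Replacing $u$ by $z$ in $m_K(u)$ costs $O_4(Nc_K^2)$. Therefore
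$$Lz_N=i\Delta_N\sum_Km_K(z)+O_*(N).$$

*Resonant triples.* On the support of $m_K$, we have $\Omega=0$ exactly when $(k_1,k_2,k_3)$ is a permutation of some $(k,j,-j)$. In that case $K\sim|k|+|j|$. Since $z$ is real, these triples contribute $i\theta(t,D)z_N$, where
$$\theta(t,k)=\sum_j\gamma(k,j)|\hat z(t,j)|^2.$$
Here $\gamma$ is real and obeys the bound in (6.3). In particular $|\theta(t,k)|\lesssim|k|$.

*Nonresonant triples.* Let $T_N=\Delta_N\sum_K(1_{\Omega\ne0}\,m_K/\Omega)(z)$. One of the three $|k_{ij}|$ is $\sim K$. So the $K$-th symbol is bounded by $CNK^{-7}$ times the reciprocal of the product of the other two.

We use the following estimate. If a symbol $\tau$ vanishes where $k_{12}k_{13}=0$ and $|\tau|\le|k_{12}k_{13}|^{-1}$ elsewhere, then
$$\|\tau(f_1,f_2,f_3)\|_{L^2}\lesssim\|f_1\|_{L^1}\|f_2\|_{L^2}\|f_3\|_{L^2}, \tag{6.4}$$
and the $L^1$ norm may be placed on any input.

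To prove it, dualize and set $k_4=-k$. Then $|k_{12}|=|k_{34}|$ and $|k_{13}|=|k_{24}|$, so the four positions play the same role. Bound the Fourier coefficients of the $L^1$ factor by their supremum. What remains has the form $\sum A\,(H*A')(H*A'')$. Here $A,A',A''\in\ell^2$ are the moduli of the other three coefficient sequences, possibly reflected, and $H(n)=1_{n\ne0}/|n|$ lies in $\ell^{4/3}$. Young's inequality $\ell^{4/3}*\ell^2\subset\ell^4$ proves (6.4).

Consequently $\|T_N\|_{\infty,2}\lesssim\sum_{K\ge N}NK^{-7}K^6\lesssim1$. The terms of $LT_N$ that contain $Lz$ have $L^1L^2$ norm
$$\lesssim\sum_KNK^{-7}\cdot K^3\cdot K^4c_K^2\lesssim N.$$
So $w_N=z_N-T_N$ satisfies the first bound and the equation in (6.2). The equation gives $\|Lw_N\|_{1,2}\lesssim N^3$. By Lemma 2.2, for every time-independent multiplier $\chi$,
$$\|\chi(D)w_N\|_5+\|\chi(D)w_N\|_{\infty,2}\lesssim N^2\sup_{N/2<|j|\le N}|\chi(j)|. \tag{6.5}$$

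*Variation of $\theta$.* Fix $k$ with $|k|\sim N$, and let $M>\kappa$. Differentiate $\sum_j\gamma(k,j)|\hat w_M(t,j)|^2$ in time. The term containing $\theta$ drops out because $\theta$ is real. What remains is the pairing of $O_*(M)$ with $\gamma(k,D)w_M$. By (6.5), the sum varies on $I$ by
$$O\big(N(N+M)^{-4}M^3\big).$$
Replacing $w_M$ by $z_M$ at time $t$, or by $\Delta_Mu$ at time $t_0$, costs $O(N(N+M)^{-4}M^{5/2})$. The sum of these bounds over $M$ is $O(1)$. The modes $|j|\le\kappa$ also contribute $O(1)$. This proves (6.3). ∎

## 7. Differences of solutions

The preceding estimates have Lipschitz versions, which we obtain as follows. Let $u,\tilde u$ be smooth mean-zero solutions with $d=\|u-\tilde u\|_{X_\kappa(I)}>0$. For any expression $F$ in the solution and any norm, consider the *pair norm*
$$\|F(u)\|+\|F(\tilde u)\|+d^{-1}\|F(u)-F(\tilde u)\|.$$
Define $a$, $\Lambda$ and $c_N$ using pair norms, and choose one sufficiently large $K_*$ for both solutions. All identities, including the splittings of the remainders, are then the same for $u$ and $\tilde u$.

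The estimates in Section 4, Lemma 5.1 and Section 6 use only the triangle inequality, linear and multilinear bounds, and Lemma 2.2. Each of these holds for pair norms. For a multilinear bound, expand the difference one slot at a time. For Lemma 2.2, apply it to each of the three components.

Hence **Proposition 4.1, Lemma 5.1 and Proposition 6.2 hold in pair norms**, provided $\|u\|_{X_\kappa}+\|\tilde u\|_{X_\kappa}+1\le R$. In particular, the difference of two corresponding error terms obeys the stated bound multiplied by $d$.

**Proposition 7.1.** *For every $R_0$ there are $\delta,C>0$ with the following property. Let $|I|\le\delta$ and $t_0\in I$. Let $u,\tilde u$ be smooth mean-zero solutions with $X_1(I)$ norms at most $R_0$. Then for every dyadic $N_1\ge1$,*
$$\|u-\tilde u\|_{L^\infty(I;H^{-2})}\le CN_1\|u(t_0)-\tilde u(t_0)\|_{H^{-2}}+C\big(\|u\|_{X_{N_1}(I)}+\|\tilde u\|_{X_{N_1}(I)}\big).$$

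*Proof.* Take $R=2R_0+1$, and let $d_0=\|u(t_0)-\tilde u(t_0)\|_{H^{-2}}$. We will choose $\kappa$, then $N_0>\kappa$, then $\delta$. By Young's inequality, $d\le C(d_{\rm lo}+d_{\rm hi})$ with $C$ absolute, where
$$d_{\rm lo}^2=\sum_{\kappa\le N\le N_0}N^{-4}\|S_N(u-\tilde u)\|_{\infty,2}^2,\qquad
d_{\rm hi}^2=\sum_{N>N_0}N^{-4}\|\Delta_N(u-\tilde u)\|_{\infty,2}^2.$$

*Low frequencies.* By (4.4), $\|\rho_N-\tilde\rho_N\|_{\infty,2}\le C_RN^{1/2}d$. Consider the difference of the two equations (4.3). By Lemma 5.1, the $O_5$ terms contribute at most
$$C_RN^{-1/2}\kappa^{10/11}d\le C_RN^{1/2}d$$
in $L^1L^2$. The other terms are bounded in $L^{5/4}$, so by Hölder's inequality in time they contribute at most $C_{R,N_0}\delta^{1/5}d$. Duhamel's formula gives
$$d_{\rm lo}\le Cd_0+\big(C_R\kappa^{-3/2}+C_{R,N_0}\delta^{1/5}\big)d. \tag{7.1}$$
Fix $\kappa$ so that $C_R\kappa^{-3/2}$ is small. Constants may now depend on $\kappa$, but not on $N_0$ or $N_1$.

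*High frequencies.* By (6.3) in pair norms,
$$|\theta(t,k)-\tilde\theta(t,k)|\lesssim|k|d_0+d.$$
The key point is that the factor $|k|$ multiplies only the initial difference.

Let $W=w_N-\tilde w_N$. Then $\|W\|_5+\|W\|_{\infty,2}\lesssim N^2d$, and
$$LW=i\theta(t,D)W+i(\theta-\tilde\theta)(t,D)\tilde w_N+O_*(Nd).$$
Since $\theta$ is real, the $L^2$ energy identity gives
$$\|W\|_{\infty,2}^2\lesssim\|W(t_0)\|_{L^2}^2+\delta(Nd_0+d)N^2c_N\|W\|_{\infty,2}+N^3d^2.$$
Also $\|W-\Delta_N(u-\tilde u)\|_{\infty,2}\lesssim N^{1/2}d$. Hence
$$N^{-2}\|\Delta_N(u-\tilde u)\|_{\infty,2}\lesssim N^{-2}\|\Delta_N(u-\tilde u)(t_0)\|_{L^2}+\delta(Nd_0+d)c_N+N^{-1/2}d.$$
Use this for $N_0<N\le N_1$, and the triangle inequality for $N>N_1$. We obtain
$$d_{\rm hi}\lesssim N_1d_0+(\delta+N_0^{-1/2})d+\|u\|_{X_{N_1}}+\|\tilde u\|_{X_{N_1}}. \tag{7.2}$$
Choose $N_0$ large and then $\delta$ small. The multiples of $d$ in (7.1) and (7.2) can then be absorbed. Since $\|u-\tilde u\|_{L^\infty H^{-2}}\lesssim\kappa^2d$, the proposition follows. ∎

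**Proof of Theorem 1.1.** Let $(u_0^n)$ be a sequence of smooth mean-zero data that is Cauchy in $H^s$. By (5.1), the solutions $u^n$ are bounded in $X_1([-T,T])$. Since the data are precompact in $H^{-2}$, (5.1) also gives
$$\lim_{N_1\to\infty}\ \sup_n\|u^n\|_{X_{N_1}([-T,T])}=0.$$
Apply Proposition 7.1 to $u^n$ and $u^m$. Let $n,m\to\infty$, and then $N_1\to\infty$. This shows that $(u^n)$ is Cauchy in $C(I;H^{-2})$ on any interval $I\subset[-T,T]$ of length at most $\delta$, provided it is Cauchy at one time in $I$. Finitely many such intervals cover $[-T,T]$.

By (5.2), the high-frequency tails of $u^n(t)$ in $H^s$ are small uniformly in $n$ and $t$. So $(u^n)$ is Cauchy in $C([-T,T];H^s)$.

For data with mean $\bar u$, write $u(t,x)=\bar u+v(t,x-2\bar ut)$, where $v$ is a mean-zero solution. Translations are strongly continuous on $H^s$, so the same conclusion holds.

Thus the solution map sends Cauchy sequences to Cauchy sequences, and it has a unique continuous extension. The group law and (1.2) pass to the limit. ∎

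## 8. Ill-posedness below $H^{-2}$

The mechanism is a transfer from high to low frequencies, as in [10, 17].

**Proof of Theorem 1.2.** We may assume $T\le1$. Let $u$ be the solution with data
$$u_0=2\varepsilon n^2\big(\cos nx+\cos(n+1)x\big),\qquad0<\varepsilon\le1.$$
For fixed $\varepsilon$, these data tend to $0$ in $H^s$ as $n\to\infty$, for every $s<-2$. By Section 5 we can fix $R$ and $\kappa$, independent of $n$ and $\varepsilon$, so that $a\le\Lambda\lesssim\varepsilon$ on $I=[0,T]$.

Take $\eta\in C_c^\infty(0,T)$ with $\int\eta=1$, and define
$$\ell(f)=\int\eta(t)e^{-ip(1)t}\hat f(t,1)\,dt,\qquad\hat f(t,1)=\frac1{2\pi}\int_{\mathbb T} e^{-ix}f\,dx.$$
Then $|\ell(f)|+|\ell(Lf)|\lesssim\|f\|_1$. Let $N\ge\kappa$, $n>32N$ and $K_*\ge n+1$. By (4.2),
$$\ell(u)=\ell(Y_N)+\ell(r_N)+O(\varepsilon^3).$$

*The term $r_N$.* Put $\tilde b_K=ib_K/(k_1k_2Q)$. It has $\mathcal B$ norm $O(K^{-8})$, and $i\Omega\tilde b_K=b_K$ when $k=1$. With $Y=Y_{2K}$, (3.1) gives
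$$\ell(b_K(Y))=\ell(L\tilde b_K(Y))-2\ell(\tilde b_K(Y,LY))=O(\varepsilon^2K^{-1}).$$
Since $b_K(u)-b_K(Y)=O_3(K^{-2})$, summing in $K$ gives $\ell(r_N)=O(\varepsilon^2/N)$.

*The term $Y_N$.* We have $S_{16N}u_0=0$. So (4.3) and (4.4), at scale $16N$, give $\|S_{16N}u\|_{\infty,2}\le C_N\varepsilon^2$. Then (4.3) at scale $N$ gives $\|LY_N\|_1\le C_N\varepsilon^3$. Hence, up to an error $C_N\varepsilon^3$, the quantity $\ell(Y_N)$ equals
$$-\hat r_N(0,1)=\frac{2\varepsilon^2n^4}{n(n+1)\,Q(n+1,-n)}.$$
This tends to $\frac25\varepsilon^2$ as $n\to\infty$. Therefore
$$\limsup_{n\to\infty}\big|\ell(u)-\tfrac25\varepsilon^2\big|\le C\varepsilon^2/N+C_N\varepsilon^3.$$
Choose $N$ large and then $\varepsilon$ small. Then $|\ell(u)|\ge\varepsilon^2/5$ for all large $n$, so the solutions do not tend to $0$ as distributions. ∎
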